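# Convergence of the Front-Tracking Method for Two-Phase Flow with Surface Tension in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the front-tracking method for two immiscible viscous fluids in three dimensions, with surface tension and arbitrary positive densities and viscosities. The Navier-Stokes equations are discretized on a fixed staggered grid of width $h$. The interface is a moving surface of flat triangles, coupled to the grid by a discrete delta function. We prove that the fully discrete method converges on any time interval on which the exact solution is smooth, provided that the triangles are small compared with $h$ and the time step is small compared with $h^2$. The velocity, the phases, and the position and normal of the front converge at the rate $h^{1/2}$. Remeshing is allowed, and the computed front is not assumed to remain regular or embedded.

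## 1 Introduction

The front-tracking method of Unverdi and Tryggvason [UT] adapts Peskin's immersed boundary method [Pe] to bubbles and drops. A single set of fluid equations is solved on a fixed grid. A triangulated surface moves through the grid, exerts surface tension on the fluid, and determines the density and the viscosity. The method has become a standard tool in the simulation of multiphase flow; see [Tr] and the references therein. To our knowledge, its convergence has not been proved, even for two identical fluids.

Related methods have been analyzed in several settings. Mori [Mo] proved convergence of the immersed boundary method for the Stokes velocity generated by a given force on a fixed curve. Tong [To] treated a moving string in 2-D Stokes flow with a regularized delta function but no grid, assuming either uniform bounds on the approximations or a frequency cut-off. Milewski and Peskin [MP] treated a moving particle whose mollification is part of the model. For finite elements fitted to the interface, there are error estimates with prescribed interface motion [LSW], for two-phase Navier-Stokes flow without surface tension [LMQ], and for two-phase Stokes flow with surface tension [BGV]. Fernández, Li and Olshanskii [FLO] recently proved convergence of a semidiscrete unfitted method for fluid-structure interaction, with elements of degree at least three.

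The usual way to handle a moving interface is to combine high-order consistency with inverse inequalities, which keeps the computed interface uniformly regular. This is not available for front tracking. The method smears the jumps of the pressure and of the velocity gradient over a few cells, so its consistency error in the energy norm is of order $h^{1/2}$. An error of that size does not prevent a surface from crumpling or crossing itself.

A related analysis is that of Lin and Tong [LT] on an elastic string in 2-D Stokes flow. They extract from the string velocity a dissipative principal part, and control the more regular remainder by the dissipation. They also show that the energy in excess of that of a circle with the same area measures the squared $H^1$-distance to equilibrium. Both steps have loose analogues in our treatment of the discrete problem. We split the discrete surface tension into the first variation of an excess energy and a remainder of bounded density. The first part is never estimated in the error balance, because its work on the fluid cancels the change of the excess energy. The remainder is controlled by the viscous dissipation.

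For a moving reference surface, the appropriate excess energy is the relative entropy of Fischer and Hensel [FH]; see also [JS]. They used it to prove weak-strong uniqueness for two-phase flow, and the idea of adapting the reference velocity to the perturbed interface is also theirs. With unequal viscosities, their stability estimate has an exponent that deteriorates in time. We cannot afford such a loss, since the discretization produces terms of size $E^2/h$ when the excess energy is $E$. The main new ingredient is a reference velocity that gives a linear estimate. It is uniformly Lipschitz, it is smooth near most of the computed front, and its time derivative is under control.

### 1.1 The two-phase flow problem in three dimensions

Let $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. One fluid occupies $\Omega(t)\subset\mathbb T^3$, and the other fills the complement. Let $\chi$ be the indicator function of $\Omega(t)$, let $\nu$ be the outer normal of $\Gamma(t)=\partial\Omega(t)$, and let $\kappa=\operatorname{div}_\Gamma\nu$. The signs $-$ and $+$ refer to the inside and the outside. Given $\rho_\pm,\mu_\pm>0$ and constant body forces $f_\pm$, put $\rho(c)=c\rho_-+(1-c)\rho_+$, and define $\mu(c)$ and $f(c)$ in the same way. With the surface tension normalized to $1$, the equations away from $\Gamma(t)$ are

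$$
\begin{gathered}
\rho(\chi)(\partial_tu+u\cdot\nabla u)=\operatorname{div}\Sigma+f(\chi),\qquad \operatorname{div}u=0,\\
\Sigma=\mu(\chi)(\nabla u+\nabla u^T)-p\,Id .
\end{gathered}\tag{1}
$$

The interface moves with the fluid, and on it

$$
u^-=u^+,\qquad(\Sigma^--\Sigma^+)\nu=-\kappa\nu.\tag{2}
$$

We call a solution *smooth* on $[0,T]$ if $\Gamma(t)$ is a smooth family of closed embedded surfaces, and $u,p$ are smooth in space and time up to the boundary of each phase. The number of drops and their genus are arbitrary. See [PS] for the local theory of such problems.

### 1.2 Front-tracking formulation

Let $1/h$ be an integer. A *grid function* is a function on a translate of the lattice $h\mathbb Z^3/\mathbb Z^3$. We identify it with the step function that is constant on the cubes of side $h$ centered at the lattice points. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mathbb T^3)$. Set

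$$
D_jg=\frac{g(\cdot+\frac h2e_j)-g(\cdot-\frac h2e_j)}h,\qquad D^0_jg=\frac{g(\cdot+he_j)-g(\cdot-he_j)}{2h},
$$

and $\nabla_h=(D_1,D_2,D_3)$. The pressure lives on $h\mathbb Z^3$, and the velocity component $v_i$ on $h\mathbb Z^3+\frac h2e_i$. For a vector field $z$, the grid velocity $Pz$ is obtained by averaging $z_i$ first over cubes of side $h$, and then over the cell faces normal to $e_i$.

Let $\varphi\ge0$ be even, compactly supported and of class $C^{1,1}$, with

$$
\sum_{l\in\mathbb Z}\varphi(s-l)=1,\qquad\sum_{l\in\mathbb Z}(s-l)\varphi(s-l)=0.
$$

Peskin's four-point function and the quadratic and cubic B-splines are examples. Define

$$
\delta_h(x)=h^{-3}\prod_i\varphi(x_i/h),\qquad Ig(x)=h^3\sum_yg(y)\delta_h(x-y).
$$

A *front* is a closed oriented surface $\Gamma$ made of flat triangles, together with an integer-valued function $\omega$, its winding number, such that $\nabla\omega=-\mathbf n\,dA|_\Gamma$. Self-intersections are allowed. Integrals over $\Gamma$ and the area $|\Gamma|$ count multiplicity. When the front moves, $\omega$ changes by the signed multiplicity of the swept region. We put $\chi_\Gamma=1_{\{\omega\ge1\}}$. If $\Gamma$ is the boundary of a polyhedron, this is the indicator function of the polyhedron.

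The force on a vertex $X$ is $F_X=-\partial|\Gamma|/\partial X$. It equals the pull of a unit tension along the polygon through the midpoints of the edges at $X$. Let $Jv$ be the piecewise affine function on $\Gamma$ that agrees with $Iv$ at the vertices. Then

$$
\sum_XF_X\cdot Iv(X)=-\int_\Gamma\operatorname{div}_\Gamma Jv.\tag{3}
$$

Fix $\Lambda>0$, $\theta\in(0,1]$ and a time step $\tau$, and put $t_n=n\tau$. A front is *resolved* if all its triangles have circumradius at most $\theta h$. We write $\chi^n=\chi_{\Gamma^n}$. The method starts from $u^0=Pu(0)$ and a resolved front with

$$
|\Gamma^0|\le|\Gamma(0)|+\Lambda h,\qquad\|\chi^0-\chi(0)\|_{L^1}\le\Lambda h.\tag{4}
$$

For $n\ge1$ it proceeds as follows.

*Step 1 (advection).* Move each vertex $X$ of $\Gamma^{n-1}$ to $X+\tau Iu^{n-1}(X)$. Call the result $\tilde\Gamma^n$.

*Step 2 (remeshing).* Choose any resolved front $\Gamma^n$ such that

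$$
|\Gamma^n|\le|\tilde\Gamma^n|+\Lambda h\tau,\qquad\|\chi^n-\chi_{\tilde\Gamma^n}\|_{L^1}\le\Lambda h\tau.\tag{5}
$$

*Step 3 (fluid).* Let $\rho^n,\mu^n,f^n$ be the values of $\rho,\mu,f$ at $\delta_h*\chi^n$, and let $m=\rho^{n-1}Iu^{n-1}$. Solve $\sum_iD_iu^n_i=0$ and

$$
\begin{aligned}
&\frac{(\rho^n+\rho^{n-1})u_i^n-2\rho^{n-1}u_i^{n-1}}{2\tau}+\frac12\sum_j\big[m_jD_j^0u_i^n+D_j^0(m_ju_i^n)\big]+D_ip^n\\
&\qquad=\sum_jD_j\big[\mu^n(D_ju_i^n+D_iu_j^n)\big]+f_i^n+\sum_{X\in\Gamma^n}F_{X,i}\,\delta_h(\cdot-X).
\end{aligned}\tag{6}
$$

Coefficients are always sampled on the lattice where they are used. The inertial terms are written in the energy-stable form used in [BGN]. The linear system (6) is coercive on discretely divergence-free fields, so it determines $u^n$ uniquely.

Step 2 is possible whenever $\tilde\Gamma^n$ has no degenerate triangle, since midpoint subdivision halves all circumradii without changing the surface. Edge flips, edge collapses and volume corrections are also permitted within the tolerance (5).

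### 1.3 Main results

**Theorem 1 (Convergence of the front-tracking method).** *Let $(u,p,\Gamma)$ be a smooth solution of (1)-(2) on $[0,T]$, and let $\bar\nu$ be a smooth extension of its normal. There exist $\theta_0,h_0,C>0$ with the following property. If*

$$
h\le h_0,\qquad\theta\le\theta_0,\qquad\tau\le\theta h^2,
$$

*then no triangle degenerates up to time $T$. Whatever choices are made in Step 2, for all $t_n\le T$,*

$$
\|u^n-u(t_n)\|+\|\chi^n-\chi(t_n)\|_{L^1}+\big||\Gamma^n|-|\Gamma(t_n)|\big|\le Ch^{1/2},\tag{7}
$$

$$
\int_{\Gamma^n}\Big(\operatorname{dist}(x,\Gamma(t_n))^2+|\mathbf n-\bar\nu|^2\Big)\,dA\le Ch.\tag{8}
$$

*Moreover,*

$$
\tau\sum_{t_n\le T}\|\nabla_hu^n-\nabla u(t_n)\|^2\le Ch^{1/2},\tag{9}
$$

*and the right-hand side of (9) can be replaced by $Ch$ if $\mu_+=\mu_-$.*

**Remark 1.** Neither the solution nor $T$ has to be small, but $\theta_0$ depends on both. If $\theta\to0$ as $h\to0$, however slowly, the method converges for every smooth solution.

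Below, $C$ may depend on the exact solution, $T$, the physical constants, $\varphi$ and $\Lambda$. It never depends on $h$, $\tau$, $\theta$ or $n$.

Section 2 introduces the excess energy and the splitting of the force. In Section 3 we approximate the front by a Lipschitz graph and construct the reference velocity. Section 4 contains the estimates for one time step, and Theorem 1 is proved in Section 5. Three auxiliary lemmas are proved in the Appendix.

## 2 Problem Reformulation and the Excess Energy

### 2.1 Structure of the flow field

The exact velocity has a kink along the interface. We first isolate it.

**Lemma 1.** *There are smooth vector fields $U$ and $b_0$ on $\mathbb T^3\times[0,T]$, with $\operatorname{div}U=0$ and $b_0$ supported in a thin neighborhood of $\Gamma(t)$, such that*

$$u=U+\operatorname{curl}\big(\operatorname{dist}(\cdot,\Omega(t))^2\,b_0\big).$$

The proof is in Appendix A.1. We extend $U$ as a smooth divergence-free field slightly beyond time $T$. Its flow $\Theta_t$ preserves volume and carries $\Omega(0)$ to $\Omega(t)$.

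For small $r_0\in(0,1)$, we use the coordinates

$$
Y_t(y,r)=\Theta_t\big(y+r\nu(y,0)\big),\qquad y\in\Gamma(0),\quad|r|<r_0,
$$

and call their image the *tube*. Choose a smooth function $d(\cdot,0)$ which equals $r$ in the tube, is at most $-r_0$ in the rest of $\Omega(0)$, and is at least $r_0$ elsewhere. Define $d$ at later times by

$$
\partial_td+U\cdot\nabla d=0.
$$

In the tube we put $\nu=\nabla d/|\nabla d|$. Near $\Gamma(t)$, the signed distance is a smooth positive multiple of $d$. Hence, with a smooth field $b$,

$$
u=U+\operatorname{curl}(d_+^2b).\tag{10}
$$

Thus $u^-=U$ and $u^+=U+\operatorname{curl}(d^2b)$ extend the velocities of the two phases smoothly to $\mathbb T^3$. We also extend $p^\pm$ smoothly, and define $\Sigma^\pm$ from these extensions.

### 2.2 The excess energy and the principal part of the force

Choose $\zeta\in C_c^\infty(-r_0,r_0)$ with $\zeta(0)=1$ and $0\le\zeta(r)\le1-r^2$ on $(-r_0,r_0)$. Put

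$$
\xi=\zeta(d)\nu,\qquad q=\operatorname{div}\xi-d.
$$

Note that $q=\kappa$ on $\Gamma(t)$. Following [FH], the excess energy of a front at time $t$ is

$$
E(\Gamma,t)=|\Gamma|-\int\chi_\Gamma\,q-\int\chi\,d.\tag{11}
$$

The last integral is constant in time, because both factors are transported by $U$.

Let $\Gamma^*$ be the reduced boundary of the polyhedral set $\{\omega\ge1\}$. Through almost every point of $\Gamma^*$ passes a triangle with the same orientation, so we regard $\Gamma^*$ as a part of $\Gamma$. By the divergence theorem,

$$
E=\big(|\Gamma|-|\Gamma^*|\big)+\int_{\Gamma^*}(1-\xi\cdot\mathbf n)+\int|\chi_\Gamma-\chi||d|.\tag{12}
$$

All three terms are nonnegative. Outside the tube $1-\xi\cdot\mathbf n=1$, while inside it

$$
d^2+|\mathbf n-\nu|^2\le5(1-\xi\cdot\mathbf n).\tag{13}
$$

We split the force (3) by writing

$$
\int_\Gamma\operatorname{div}_\Gamma Jv=\mathcal W(v)+\int\chi_\Gamma\operatorname{div}(q\,Iv).\tag{14}
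$$

This defines the principal part $\mathcal W$, a discrete first variation of $E$. The remainder is a normal force on $\Gamma^*$ with smooth density. The next lemma says that transport by $U$ changes $E$ at a rate $O(E)$.

**Lemma 2.** *For every front,*

$$
\Big|\int_\Gamma\operatorname{div}_\Gamma U-\int\chi_\Gamma\big(\partial_tq+\operatorname{div}(qU)\big)\Big|\le CE.
$$

*Proof.* Let $S=(\partial_jU_i)_{ij}$. By (12), the first integral equals $-\int_{\Gamma^*}\mathbf n\cdot S\mathbf n+O(E)$. Since $d$ is transported by $U$ and $\operatorname{div}U=0$,

$$
\begin{gathered}
\partial_tq+\operatorname{div}(qU)=\operatorname{div}(\partial_t\xi+U\cdot\nabla\xi-S\xi),\\
\partial_t\xi+U\cdot\nabla\xi=-S^T\xi+(\nu\cdot S\nu)\xi.
\end{gathered}
$$

Up to $O(E)$, the expression to be estimated is therefore

$$
-\int_{\Gamma^*}\Big[(\mathbf n-\xi)\cdot S(\mathbf n-\xi)+(\nu\cdot S\nu)\,(\mathbf n-\xi)\cdot\xi\Big].
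$$

Both $|\mathbf n-\xi|^2$ and $|(\mathbf n-\xi)\cdot\xi|$ are at most $3(1-\xi\cdot\mathbf n)$. ∎

## 3 A Priori Estimates

### 3.1 Preliminaries

Let $|F|_*(x)$ be the essential supremum of $|F|$ over $B(x,ch)$, and let

$$
\operatorname{osc}F=\sup_{|a|\le ch}\|F(\cdot+a)-F\|.
$$

Here $c$ is a constant that may be increased finitely many times. For grid functions, put $\|g\|_{1,h}^2=\|g\|^2+\|\nabla_hg\|^2$. We use the standard Sobolev and inverse inequalities

$$
\begin{gathered}
\|g\|_{L^6}+h^{1/2}\|g\|_{L^\infty}\le C\|g\|_{1,h},\\
h^{1/2}\|g\|_{L^3}+h\|g\|_{1,h}+h^{3/2}\|g\|_{L^\infty}\le C\|g\|.
\end{gathered}\tag{15}
$$

Errors supported in thin layers will be measured by

$$
[F]=\sup\Big\{\int|F||W|:\ \|W\|_{H^1}\le1\Big\}\le\|F\|.
$$

For a grid function $g$, adding finitely many translates of the trilinear interpolant of $|g|$ gives a function $W$ with

$$
|g|_*\le W,\qquad\|W\|_{H^1}\le C\|g\|_{1,h}.\tag{16}
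$$

In particular, $\int|F||g|\le C[F]\|g\|_{1,h}$.

A *local average* of $F$ is a grid function $\langle F\rangle(y)=\int F(y+ha)k(a)\,da$, where $k$ is a fixed bounded, compactly supported kernel with integral one. The kernel may differ between occurrences. Bounding $|\langle F\rangle|$ by an average of translates of $|F|$, and arguing similarly for the difference, we get

$$
\|\langle F\rangle\|_{L^r}\le C\|F\|_{L^r},\qquad[\langle F\rangle]\le C[F],\qquad\|\langle F\rangle-F\|\le C\operatorname{osc}F.\tag{17}
$$

The interpolant $Iv$ is in general not divergence-free. For the analysis only, we use a reconstruction of the type considered in [GG],

$$
(Rv)_i(x)=\frac1h\int_{-h/2}^{h/2}Iv_i(x+se_i)\,ds.
$$

**Lemma 3.**

1. *We have $|Ig-g|+h|\nabla Ig|+h^2|\nabla^2Ig|\le Ch|\nabla_hg|_*$ and $\int F\,\partial_jIg=(\langle F\rangle,D_jg)$. The same holds for each component of $R$.*
2. *If $\sum_iD_iv_i=0$, then $\operatorname{div}Rv=0$. If $\operatorname{div}z=0$, then $\sum_iD_i(Pz)_i=0$.*
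3. *$Pz$ is a local average of $z$, and $D_jPz$, $D_j^0Pz$ are local averages of $\partial_jz$. Moreover, $\|\nabla IPz-\nabla z\|\le C\operatorname{osc}\nabla z$.*
4. *On a resolved front, $|Jv-Iv|\le C\theta h|\nabla_hv|_*$ and $|\nabla_\Gamma Jv|\le C|\nabla_hv|_*$.*
5. *There is $c_0>0$ such that, if $x$ lies on a resolved front and $z=U$ in $B(x,c_0h)$, then at $x$*
$$
|IPz-U|+|JPz-U|+|\nabla_\Gamma(JPz-U)|\le Ch.
$$

The proof is in Appendix A.2.

We also need a bound for swept volumes. Let $V_0,V_1$ be displacements of a front with $|V_k|\le h$ and $|\nabla_\Gamma V_k|\le1$. Let $\omega_k$ be the winding number of the displaced surface, and put $\chi_k=1_{\{\omega_k\ge1\}}$. By the homotopy formula [Fe, 4.1.9], $\omega_1-\omega_0$ is the signed multiplicity of the map

$$
(x,s)\mapsto x+(1-s)V_0(x)+sV_1(x),\qquad(x,s)\in\Gamma\times[0,1].
$$

The Jacobian of this map is at most $C|V_1-V_0|$, and $|\chi_1-\chi_0|\le|\omega_1-\omega_0|$. The area formula gives

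$$
\|\chi_1-\chi_0\|_{L^1}\le C\int_\Gamma|V_1-V_0|.\tag{18}
$$

If $x+V_0$ is the restriction of a diffeomorphism $\Phi$ of $\mathbb T^3$ close to the identity, then $\chi_0=\chi_\Gamma\circ\Phi^{-1}$.

### 3.2 A Lipschitz graph close to the front

We need a Lipschitz approximation of the front which depends on the front in a Lipschitz way in $L^1$. We obtain it by projecting onto functions of bounded slope, as in models of sandpiles [EFG].

**Lemma 4.** *On the lattice $h\mathbb Z^2/\mathbb Z^2$, let $\mathcal P$ be the $L^2$-projection onto the convex set $\{g:|D_1g|\le\alpha,\ |D_2g|\le\alpha\}$, where $0<\alpha\le1$. Then $\|\mathcal Pg\|_{L^2}\le\|g\|_{L^2}$, and $\mathcal P$ is a contraction in $L^1$. Moreover,*

$$
\|\nabla_h\mathcal Pg\|_{L^2}^2+|\{\mathcal Pg\ne g\}|\le C_\alpha\sum_{i=1}^2\int\min\{|D_ig|^2,|D_ig|\}.
$$

The proof is in Appendix A.3.

Cover $\Gamma(0)$ by $\ell$ charts, each identified with an open subset of $\mathbb T^2$. Take a subordinate partition of unity $\beta_j$, and cut-offs $0\le\tilde\beta_j\le1$ supported in the charts and equal to $1$ on $\operatorname{supp}\beta_j$. Fix $\alpha=1/(8\ell)$. Given a front $\Gamma$ and a time $t$, define its height by

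$$
\eta(y)=\int_{-r_0}^{r_0}\chi_\Gamma(Y_t(y,r))\,dr-r_0.\tag{19}
$$

Average $\beta_j\eta$ over the squares of side $h$ in $\mathbb T^2$, apply $\mathcal P$, and let $g_j$ be the bilinear interpolant of the result. With a constant $M$ chosen below, put

$$
G=Mh+\sum_j\tilde\beta_jg_j,\qquad\Omega_G=\{d\le-r_0\}\cup\{Y_t(y,r):r<G(y)\}.
$$

Let $\chi_G$, $\Gamma_G$ and $\mathbf n_G$ denote the indicator function, boundary and outer normal of $\Omega_G$.

**Proposition 1.** *For a suitable $M$, the following holds whenever $h$ and $E=E(\Gamma,t)$ are sufficiently small.*

1. *$\|\nabla g_j\|_{L^\infty}\le2\alpha$, $\|g_j\|_{H^1}^2\le CE$ and $\|g_j\|_{L^\infty}\le CE^{1/4}$. The map $\eta\mapsto g_j$ is Lipschitz in $L^1$, uniformly in $h$.*
2. *$\|\chi_\Gamma-\chi_G\|_{L^1}\le C(E+h)$ and $[\chi_G-\chi]\le C\|G\|_{L^2}$.*
3. *There is a decomposition $\Gamma=\Gamma_{\rm good}\cup\Gamma_{\rm bad}$ with $|\Gamma_{\rm bad}|\le CE$. For $x\in\Gamma_{\rm good}$ we have $B(x,c_0h)\subset\Omega_G$. For every $F$,*
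$$
\int_{\Gamma_{\rm good}}|F|_*\le C\int_{\Gamma_G}|F|_*.
$$

*Proof.* Pull back the set $\{\chi_\Gamma=1\}$ by $Y_t$ to a set $\mathcal A\subset\Gamma(0)\times(-r_0,r_0)$. Let $N=(N_y,N_r)$ be its outer normal in the product metric. The area elements before and after the pull-back are comparable, and $1-N_r\le C|\mathbf n-\nu|^2$. By (12) and (13),

$$
\int_{\partial^*\mathcal A}(1-N_r+r^2)\le CE.\tag{20}
$$

Call $y$ *regular* if the slice of $\mathcal A$ over $y$ is $(-r_0,\eta(y))$, with $|\eta(y)|<r_0$. On almost every other slice, the indicator function of $\mathcal A$ either jumps upward somewhere or is constant. Slices of the first kind have measure at most $\int_{\partial^*\mathcal A}(N_r)_-\le CE$. Those of the second kind have measure at most $CE$, by the last term in (12). Hence, using (20) again,

$$
|\{y\text{ not regular}\}|+\|\eta\|_{L^2}^2\le CE.\tag{21}
$$

For a Borel set $B\subset\Gamma(0)$, let $\mathcal S_B$ be the part of $\partial^*\mathcal A$ over $B$. Define a measure of total mass at most $CE$ by

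$$
\mathfrak m(B)=\int_{\mathcal S_B}(1-N_r)+\int_B\eta^2.
$$

The signed jumps along a slice telescope, so $\int_{\mathcal S_B}N_r\le|B|$. Consequently

$$
|\mathcal S_B|\le|B|+\mathfrak m(B).\tag{22}
$$

The total variation of $\eta$ on $B$ is at most $\int_{\mathcal S_B}|N_y|$, and $|N_y|^2\le2(1-N_r)$. By (22) and the Cauchy-Schwarz inequality, $\eta_j=\beta_j\eta$ satisfies

$$
|\nabla\eta_j|(B)\le C\Big(\sqrt{|B|\,\mathfrak m(B)}+\mathfrak m(B)\Big).\tag{23}
$$

Let $\bar\eta_j$ denote the averages of $\eta_j$ over the squares. If $B$ is the union of two adjacent squares, the corresponding difference quotient of $\bar\eta_j$ has absolute value $s\le Ch^{-2}|\nabla\eta_j|(B)$. By (23), $h^2\min\{s^2,s\}\le C\mathfrak m(B)$. Summing and applying Lemma 4, we obtain

$$
\|g_j\|_{H^1}^2+|\{\mathcal P\bar\eta_j\ne\bar\eta_j\}|\le CE.
$$

The uniform bound on $g_j$ follows from its $L^2$ and Lipschitz bounds. The $L^1$-statement follows from Lemma 4. This proves part 1.

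On each square $Q$, the Sobolev-Poincaré inequality gives $\|\eta_j-\bar\eta_j\|_{L^2(Q)}\le C|\nabla\eta_j|(Q)$. Therefore, by (23),

$$
\big|Q\cap\{|\eta_j-\bar\eta_j|>h\}\big|\le\min\big\{h^2,\ Ch^{-2}|\nabla\eta_j|(Q)^2\big\}\le C\mathfrak m(Q).
$$

Also $|g_j-\mathcal P\bar\eta_j|\le h$. Together with (21), this shows that outside a set $B_0$ of measure $CE$, the point $y$ is regular and

$$
\Big|\eta(y)-\sum_j\tilde\beta_jg_j(y)\Big|\le2\ell h.\tag{24}
$$

The first estimate in part 2 follows from (24) inside the tube, and from (12) outside it. For the second, the one-dimensional Sobolev inequality in $r$ gives

$$
\int|\chi_G-\chi||W|\le C\int_{\Gamma(0)}|G(y)|\sup_r|W(Y_t(y,r))|\,dy\le C\|G\|_{L^2}\|W\|_{H^1}.
$$

Finally, let $\Gamma_{\rm good}$ consist of the points $Y_t(y,\eta(y))$ of $\Gamma^*$ with $y\notin B_0$ and $N_r\ge\frac12$. By (12), (20) and (22), the rest of $\Gamma$ has area at most $CE$.

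The function $r-\sum_j\tilde\beta_jg_j(y)$ is uniformly Lipschitz in the tube, and by (24) it is at most $2\ell h$ on $\Gamma_{\rm good}$. It is thus less than $Mh$ within distance $c_0h$ of $\Gamma_{\rm good}$, once $M$ is a large enough constant.

On $\Gamma_{\rm good}$ we have $dA\le C\,dy$, and each point is within distance $Ch$ of the point of $\Gamma_G$ over the same $y$. This proves the last inequality. ∎

### 3.3 The reference velocity

Write

$$
E^n=E(\Gamma^n,t_n),\qquad\epsilon_n^2=h+E^{n-1}+E^n,\qquad E^{-1}=0.
$$

Suppose these quantities are small. Let $\eta^n$ and $g_j^n$ correspond to $(\Gamma^n,t_n)$. Interpolate the $g_j^n$ linearly in time, which also defines $G$ and $\Omega_G$ at intermediate times. For a quantity with smooth extensions $F^\pm$ from the two phases, set

$$
F_G=\chi_GF^-+(1-\chi_G)F^+.
$$

Since $\Gamma_G$ is a uniformly Lipschitz graph, $\operatorname{osc}F_G\le Ch^{1/2}$. Hence (17) and the bound on $[\chi_G-\chi]$ imply, for $t\in[t_{n-1},t_n]$,

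$$
\begin{gathered}
\|\langle F_G\rangle-F_G\|\le Ch^{1/2},\\
[F_G(t)-F(t_n)]+[\langle F_G(t)\rangle-F(t_n)]\le C\epsilon_n,
\end{gathered}\tag{25}
$$

where $F=\chi F^-+(1-\chi)F^+$.

We now move the kink in (10) from $\Gamma(t)$ to $\Gamma_G$.

**Proposition 2.** *There is a divergence-free field $z$, Lipschitz in space and time, such that $z(t)$ is determined by the $g_j(t)$ and $z=U$ in $\Omega_G$. For $t\in[t_{n-1},t_n]$,*

$$
\|z\|_{W^{1,\infty}}\le C,\qquad\|z-u\|+\|\nabla z-(\nabla u)_G\|\le C\epsilon_n,\tag{26}
$$

$$
\|\partial_tz-(\partial_tu)_G\|_{L^{4/3}}\le C\epsilon_n+C\tau^{-1}\|\eta^n-\eta^{n-1}\|_{L^1}.\tag{27}
$$

*Proof.* We use a regularized distance, as in [Li]. Let $\varpi$ be a standard mollifier supported in the unit disc, and let $\vartheta\in C_c^\infty(-r_0,r_0)$ be a cut-off equal to $1$ near $0$. For $\sigma\ge0$, put

$$
H(y,\sigma)=\vartheta(\sigma)\Big(Mh+\sum_j\tilde\beta_j(y)\int g_j(y+\sigma a)\varpi(a)\,da\Big).
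$$

Then $H(y,0)=G(y)$. Part 1 of Proposition 1 and the choice of $\alpha$ give $|\partial_\sigma H|\le\frac12$. By Young's inequality, for each $\sigma>0$,

$$
\big\||H|+|\nabla H|+\sigma|\nabla^2H|\big\|_{L^s_y}\le C\Big(h+\sum_j\|g_j\|_{W^{1,s}}\Big),\qquad s=2,\infty,\tag{28}
$$

$$
\big\||\partial_tH|+\sigma|\nabla\partial_tH|\big\|_{L^{4/3}_y}\le C\sigma^{-1/2}\sum_j\|\partial_tg_j\|_{L^1}.\tag{29}
$$

Here the gradients are taken in $(y,\sigma)$.

Set $\psi=0$ in $\Omega_G$. At a point $Y_t(y,r)$ with $r\ge G(y)$, define $\psi\ge0$ by

$$
r=\psi+H(y,\psi).\tag{30}
$$

On $\{d\ge r_0\}$ set $\psi=d$. Finally, define

$$
z=U+\operatorname{curl}(\psi^2b).
$$

Let $\lambda$ and $\lambda'$ be the functions inside the norms in (28) and (29), evaluated at $(y,\psi)$ and extended by zero. Since $\frac12\le\partial r/\partial\psi\le\frac32$ and $\sigma^{-2/3}$ is integrable near $0$,

$$
\|\lambda\|_{L^\infty}\le C,\qquad\|\lambda\|\le C\epsilon_n,\qquad\|\lambda'\|_{L^{4/3}}\le C\tau^{-1}\|\eta^n-\eta^{n-1}\|_{L^1}.
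$$

Differentiate (30) and return to the variables $(x,t)$. On $\{\psi>0\}$ this gives

$$
\begin{gathered}
|\psi-d|+|\nabla(\psi-d)|+\psi|\nabla^2(\psi-d)|\le C\lambda,\\
|\partial_t(\psi-d)|+\psi|\nabla\partial_t(\psi-d)|\le C(\lambda+\lambda').
\end{gathered}
$$

On this set $z-u^+=\operatorname{curl}((\psi^2-d^2)b)$. In the derivatives of this expression, every second derivative of $\psi$ comes with a factor $\psi$. Therefore

$$
|z-u^+|+|\nabla(z-u^+)|\le C\lambda,\qquad|\partial_t(z-u^+)|\le C(\lambda+\lambda').
$$

The field $z$ is continuous across $\Gamma_G$, since $\psi$ is Lipschitz and vanishes there. Between $\Gamma(t)$ and $\Gamma_G$ we have $|u^+-u^-|\le C|d|\le C|G|$. Now (26) and (27) follow. ∎

The velocity error and its kinetic energy are defined by

$$
Z^n=Pz(t_n),\qquad w^n=u^n-Z^n,\qquad\mathcal K_n=\tfrac12(\rho^nw^n,w^n).
$$

Both $Z^n$ and $w^n$ are discretely divergence-free, and $|Z^n|+|\nabla_hZ^n|\le C$.

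## 4 Error Estimates over One Time Step

Let $K\ge1$, and put

$$
\gamma=\theta K^2+Kh^{1/3}.
$$

Throughout this section $\tau\le\theta h^2$, and $\gamma$ is below a small constant. Neither this constant nor the constants $C$ depend on $K$. We call the level $n$ *admissible* if

$$
E^n\le Kh,\qquad\|w^n\|^2\le Kh.
$$

Suppose $E^n\le Kh$. Then $E^n\le h^{2/3}$, Section 3 applies, and $|\Gamma^n|\le C$ by (11). A ball of radius $ch$ meets $\Gamma_G$ in area at most $Ch^2$. By this fact, (16) and the trace theorem, every grid function $g$ satisfies

$$
\int_{\Gamma_G}|g|_*^2\le C\min\big\{h^{-1}\|g\|^2,\ \|g\|_{1,h}^2\big\}.\tag{31}
$$

We apply (31) to the good part of $\Gamma^n$, and the $L^\infty$-bounds in (15) to the bad part. This gives

$$
\begin{gathered}
\int_{\Gamma^n}|g|_*\le C\min\big\{Kh^{-1/2}\|g\|,\ \|g\|_{1,h}\big\},\\
\int_{\Gamma^n}|g|_*^2\le CKh^{-2}\|g\|^2.
\end{gathered}\tag{32}
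$$

Part 5 of Lemma 3 applies at every good point. On the bad part, the integrand below is bounded. Thus

$$
\int_{\Gamma^n}\Big(|IZ^n-U|+|JZ^n-U|+|\nabla_\Gamma(JZ^n-U)|\Big)\le C(E^n+h).\tag{33}
$$

### 4.1 Motion of the front

For $\phi\in C^{1,1}(\mathbb T^3)$, put

$$
\mathcal N(\phi)=\|\phi\|_{L^\infty}+\big\||\nabla\phi|_*+h|\nabla^2\phi|_*\big\|.
$$

**Lemma 5.** *If the level $n$ is admissible, then $\tilde\Gamma^{n+1}$ has no degenerate triangle, and*

$$
\|\eta^{n+1}-\eta^n\|_{L^1}\le C\tau\big(E^n+h+\|w^n\|_{1,h}\big),\tag{34}
$$

$$
\Big|\int\frac{\chi^{n+1}-\chi^n}\tau\,\phi-\int\chi^n\operatorname{div}(\phi\,Iu^n)\Big|\le C\big(h+\gamma h^{1/2}\|w^n\|_{1,h}\big)\mathcal N(\phi).\tag{35}
$$

*Proof.* By (15), $\|u^n\|_{L^\infty}\le C\sqrt K/h$. Hence

$$
\tau\|u^n\|_{L^\infty}\le C\gamma h,\qquad\tau\|\nabla_hu^n\|_{L^\infty}\le C\gamma.
$$

By Lemma 3, $\tau|\nabla_\Gamma Ju^n|\le\frac12$, so no triangle degenerates. Likewise, with $v=Iu^n$, the map $\Phi=x+\tau v$ is a diffeomorphism. All the displacements used below satisfy the hypotheses of (18).

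Let $\Theta=\Theta_{t_{n+1}}\circ\Theta_{t_n}^{-1}=x+\tau U+O(\tau^2)$. By (19), (5) and (18),

$$
\begin{aligned}
\|\eta^{n+1}-\eta^n\|_{L^1}&\le C\|\chi^{n+1}-\chi^n\circ\Theta^{-1}\|_{L^1}\\
&\le C\tau h+C\tau\int_{\Gamma^n}|Ju^n-U|.
\end{aligned}
$$

Together with (32) and (33), this proves (34).

Similarly, by part 4 of Lemma 3 and (32),

$$
\begin{aligned}
\|\chi^{n+1}-\chi^n\circ\Phi^{-1}\|_{L^1}&\le C\tau h+C\tau\int_{\Gamma^n}|Ju^n-v|\\
&\le C\tau\big(h+\theta Kh^{1/2}\|w^n\|_{1,h}\big).
\end{aligned}
$$

It therefore suffices to prove (35) with $\chi^n\circ\Phi^{-1}$ in place of $\chi^{n+1}$. Change variables and expand $\phi(\Phi)\det\nabla\Phi$. The left-hand side is then at most

$$
C\tau\int\Big(|v|^2|\nabla^2\phi|_*+|v||\nabla v||\nabla\phi|_*+|\nabla v|^2|\phi|_*\Big).
$$

By (15) and admissibility,

$$
\begin{gathered}
\|v\|_{L^6}+\|\nabla v\|\le C(1+\|w^n\|_{1,h}),\\
\|v\|_{L^3}+h\|\nabla v\|_{L^3}\le C\sqrt K.
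\end{gathered}
$$

Hölder's inequality bounds the remainder by $C\theta\sqrt K\,h(1+\|w^n\|_{1,h})\mathcal N(\phi)$, which is sufficient. ∎

Let $\mathcal W_n$ be the principal part (14) associated with $(\Gamma^n,t_n)$.

**Proposition 3.** *If the level $n$ is admissible, then*

$$
\frac{E^{n+1}-E^n}\tau\le\mathcal W_n(w^n)+C\big(E^n+h+\gamma\|w^n\|_{1,h}^2\big).\tag{36}
$$

*Proof.* The Jacobian of a linear map from a plane into $\mathbb R^3$ is at most half its squared Frobenius norm. Together with (5), this gives

$$
|\Gamma^{n+1}|\le|\Gamma^n|+\tau\int_{\Gamma^n}\operatorname{div}_\Gamma Ju^n+\frac{\tau^2}2\int_{\Gamma^n}|\nabla_\Gamma Ju^n|^2+\Lambda h\tau.
$$

By (32), the quadratic term is at most $C\tau^2+C\tau\theta K\|w^n\|_{1,h}^2$. Apply (35) with $\phi=q(t_{n+1})$, and expand $q$ in time. We obtain

$$
\frac{E^{n+1}-E^n}\tau\le\mathcal W_n(u^n)-\int\chi^n\partial_tq+C\big(h+\gamma\|w^n\|_{1,h}^2\big).
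$$

Now insert $u^n=Z^n+w^n$. Both terms of $\mathcal W_n(Z^n)$ are integrals over parts of $\Gamma^n$. By (33), we may replace $JZ^n$ and $IZ^n$ in them by $U$, with an error $C(E^n+h)$. Lemma 2 then gives

$$
\mathcal W_n(Z^n)-\int\chi^n\partial_tq\le C(E^n+h).\qquad∎
$$

### 4.2 The flow field

Let $\underline\mu=\min\{\mu_+,\mu_-\}$.

**Proposition 4.** *Suppose that the level $n-1$ is admissible and that $E^n\le Kh$. Then*

$$
\frac{\mathcal K_n-\mathcal K_{n-1}}\tau+\underline\mu\|\nabla_hw^n\|^2\le-\mathcal W_n(w^n)+C\mathcal R_n,\tag{37}
$$

*where*

$$
\mathcal R_n=\epsilon_n\|w^n\|_{1,h}+\|w^{n-1}\|_{1,h}\big(\|w^n\|_{L^4}+\gamma\|w^n\|_{1,h}\big).
$$

*Proof.* Write $w,Z$ for the quantities at level $n$, and $w',Z'$ for those at level $n-1$. Put $v=Iu^{n-1}$. Unless stated otherwise, continuous quantities are evaluated at $t_n$.

Test (6) with $w$, and insert $u^n=Z+w$ and $u^{n-1}=Z'+w'$. The pressure drops out, and the convection operator is skew-symmetric. Moreover,

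$$
\big(\tfrac12(\rho^n+\rho^{n-1})w-\rho^{n-1}w',\,w\big)\ge\mathcal K_n-\mathcal K_{n-1}.
$$

Since $\sum_iD_iw_i=0$, summation by parts gives

$$
\tfrac12\sum_{i,j}\|D_jw_i+D_iw_j\|^2=\|\nabla_hw\|^2.
$$

By (3), the left-hand side of (37) is therefore at most

$$
-\int_{\Gamma^n}\operatorname{div}_\Gamma Jw-A_1-A_2-A_3,\tag{38}
$$

where

$$
\begin{aligned}
A_1&=\frac12\sum_i\Big(\frac{\rho^n-\rho^{n-1}}\tau,\,Z_iw_i\Big)-\frac12\sum_{i,j}\big(m_j,\,w_iD_j^0Z_i+Z_iD_j^0w_i\big),\\
A_2&=\sum_i\Big(\rho^{n-1}\Big[\frac{Z_i-Z_i'}\tau+\sum_jv_jD_j^0Z_i\Big]-f_i^n,\,w_i\Big),\\
A_3&=\sum_{i,j}\big(\mu^n(D_jZ_i+D_iZ_j),\,D_jw_i\big).
\end{aligned}
$$

*The mass defect $A_1$.* Put $\phi=\sum_iI(Z_iw_i)$ and $\varrho=\rho(\chi^{n-1})$. Then

$$
\|Z_iw_i\|_{1,h}\le C\|w\|_{1,h},\qquad\mathcal N(\phi)\le Ch^{-1/2}\|w\|_{1,h}.
$$

The first sum in $A_1$ equals $\tau^{-1}(\rho_--\rho_+)\int(\chi^n-\chi^{n-1})\phi$. By (35), it is $\int\varrho\operatorname{div}(\phi v)+O(\mathcal R_n)$.

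Part 3 of Lemma 3 and (26) give $\|\operatorname{div}IZ'\|\le C\epsilon_n$. Thus

$$
\Big|\int\varrho\,\phi\operatorname{div}v\Big|\le C\|w\|\big(\epsilon_n+\|w'\|_{1,h}\big),
$$

and the first sum equals $\int\varrho\,v\cdot\nabla\phi+O(\mathcal R_n)$.

By the discrete product rule and $\|m\|\le C$, the second sum equals

$$
\sum_{i,j}\big(m_j,D_j^0(Z_iw_i)\big)+O(h\|w\|_{1,h}).
$$

Both main terms have the form $\sum_{i,j}(F_{ij},D_j(Z_iw_i))$. In the first, $F_{ij}$ is a local average of $\varrho v_j$. In the second, it is the mean of two neighboring samples of $m_j$. In either case,

$$
|F_{ij}-\varrho v_j|\le Ch|\nabla_hu^{n-1}|_*+C|v|\,o,
$$

where $o(x)$ is the mean of $|\chi^{n-1}-\chi^{n-1}(x)|$ over $B(x,ch)$. We have $0\le o\le1$ and $\int o\le Ch|\Gamma^{n-1}|\le Ch$. Consequently,

$$
\|vo\|\le C\|o\|+C\|w'\|_{L^6}\|o\|_{L^3}\le C\big(h^{1/2}+h^{1/3}\|w'\|_{1,h}\big).
$$

The two main terms thus agree up to $O(\mathcal R_n)$, and

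$$
|A_1|\le C\mathcal R_n.\tag{39}
$$

*The inertial term $A_2$.* The quotient $(Z-Z')/\tau$ is the time average of $P\partial_tz$ over $[t_{n-1},t_n]$. By (25), (27) and (34),

$$
\begin{gathered}
\frac{Z-Z'}\tau=\partial_tu+r_1+r_2,\\
[r_1]\le C\epsilon_n,\qquad\|r_2\|_{L^{4/3}}\le C\big(\epsilon_n+\|w'\|_{1,h}\big).
\end{gathered}
$$

By Proposition 1, (17), (25) and (26), the other sampled quantities satisfy

$$
\begin{gathered}
[D_j^0Z-\partial_ju]+[\rho^{n-1}-\rho(\chi)]+[f^n-f(\chi)]\le C\epsilon_n,\\
\|v-u\|\le C(\epsilon_n+\|w'\|).
\end{gathered}
$$

The functions $D_j^0Z$, $\rho^{n-1}$, $u$, $\nabla u$ and $\partial_tu$ are bounded. We replace first the difference quotient and $v$, and then the remaining factors, using (16). Since $\|w-Rw\|\le Ch\|w\|_{1,h}$, we find

$$
A_2=\int\mathbf a\cdot Rw+O(\mathcal R_n),\qquad\mathbf a=\rho(\chi)(\partial_tu+u\cdot\nabla u)-f(\chi).\tag{40}
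$$

*The viscous term $A_3$.* Let $\mathcal T^\pm=\mu_\pm(\nabla u^\pm+(\nabla u^\pm)^T)$. Proposition 1, (25) and (26) give

$$
\|\mu^n-\mu(\chi_G)\|+\|\nabla_hZ-(\nabla u)_G\|\le C\epsilon_n.
$$

This is where moving the kink is essential: the discrete stress of $Z$ is within $C\epsilon_n$ of $\mathcal T_G$ in $L^2$. By part 1 of Lemma 3, (25) and $\operatorname{div}Rw=0$,

$$
\begin{aligned}
A_3&=\int\Sigma_G:\nabla Rw+O(\mathcal R_n)\\
&=\int_{\Gamma_G}(\Sigma^--\Sigma^+)\mathbf n_G\cdot Rw-\int(\operatorname{div}\Sigma)_G\cdot Rw+O(\mathcal R_n).
\end{aligned}
$$

By (1) and (25), $[(\operatorname{div}\Sigma)_G-\mathbf a]\le C\epsilon_n$. By (2) and the identity $q=\kappa$ on $\Gamma(t)$,

$$
|(\Sigma^--\Sigma^+)\mathbf n_G+q\,\mathbf n_G|\le C(|G|+|\nabla G|)\quad\text{on }\Gamma_G.
$$

Since $\|G\|_{H^1}\le C\epsilon_n$, the surface integral equals $-\int_{\Gamma_G}q\,\mathbf n_G\cdot Rw+O(\mathcal R_n)$. By (31), replacing $Rw$ by $Iw$ in it costs at most $Ch^{1/2}\|w\|_{1,h}$. We then apply the divergence theorem and use $\|\chi_G-\chi^n\|\le C\epsilon_n$. This yields

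$$
A_3=-\int\chi^n\operatorname{div}(q\,Iw)-\int\mathbf a\cdot Rw+O(\mathcal R_n).\tag{41}
$$

Substituting (39)-(41) into (38), and recalling (14), we obtain (37). ∎

## 5 Convergence on the Whole Time Interval

*Proof of Theorem 1.* Put $\mathcal E_n=\mathcal K_n+E^{n+1}$.

The expression (11) vanishes for the exact interface. Hence

$$
E^n=|\Gamma^n|-|\Gamma(t_n)|-\int(\chi^n-\chi)\,q,\tag{42}
$$

and (4) gives $E^0\le Ch$. By (26), $\|w^0\|^2\le Ch$ and $\|\nabla_hw^0\|\le C$. Since $u^0$ and $\nabla_hu^0$ are bounded, the first step increases the area by at most $C\tau$ and changes the indicator function by at most $C\tau$ in $L^1$. Thus

$$
E^0+\mathcal E_0+\tau\|\nabla_hw^0\|^2\le Ch.\tag{43}
$$

Suppose that the levels $0,\dots,n$ are admissible. For $1\le k\le n$, add (36) and (37). The principal parts cancel. We treat $\mathcal R_k$ by Young's inequality and the interpolation inequality

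$$
\|w\|_{L^4}\le C\|w\|^{1/4}\|w\|_{1,h}^{3/4}.
$$

If $\gamma$ is below a constant independent of $K$, we obtain

$$
\begin{aligned}
\frac{\mathcal E_k-\mathcal E_{k-1}}\tau+\frac{3\underline\mu}4\|\nabla_hw^k\|^2
&\le\frac{\underline\mu}4\|\nabla_hw^{k-1}\|^2\\
&\quad+C\big(h+E^{k-1}+\mathcal E_{k-1}+\mathcal E_k\big).
\end{aligned}
$$

Summation, (43) and the discrete Gronwall inequality give

$$
E^0+\max_{k\le n}\mathcal E_k+\tau\sum_{k\le n}\|\nabla_hw^k\|^2\le C_*h,\tag{44}
$$

where $C_*$ is independent of $K$ and $n$.

We next show that admissibility propagates. Assume $K\ge C_*$, and suppose that the levels $0,\dots,n-1$ are admissible. Then (44) holds up to $n-1$. In particular $E^n\le Kh$, so Proposition 4 applies. By (32) we have the crude bound

$$
|\mathcal W_n(w^n)|\le CKh^{-1/2}\|w^n\|_{1,h}.
$$

Inserting it in (37) and absorbing $\|\nabla_hw^n\|$, we find

$$
\mathcal K_n\le\mathcal K_{n-1}+C\tau\big(K^2h^{-1}+\epsilon_n^2+\|w^{n-1}\|_{1,h}^2+\|w^n\|^2\big).
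$$

Here $\tau K^2/h\le\gamma h$, and $\tau\|w^{n-1}\|_{1,h}^2\le C\theta Kh$ by (15). It follows that

$$
\|w^n\|^2\le C_1(C_*+1)h,
$$

with $C_1\ge1$ independent of $K$.

Fix $K\ge C_1(C_*+1)$, large enough that the level $0$ is admissible. Then choose $\theta_0$ and $h_0$ so that $\gamma$ meets the smallness conditions above. By induction, every level with $t_n\le T$ is admissible and satisfies (44). By Lemma 5, no triangle degenerates.

It remains to read off the errors. The velocity bound in (7) follows from (44) and (26). Proposition 1 gives

$$
\|\chi^n-\chi\|_{L^1}\le C\big(E^n+h+\|G\|_{L^1}\big)\le Ch^{1/2},
$$

and (42) then gives the bound on the area. Estimate (8) follows from (12) and (13).

Finally, (25) and (26) imply

$$
\|\nabla_hu^n-\nabla u\|\le\|\nabla_hw^n\|+Ch^{1/2}+\|(\nabla u)_G-\nabla u\|.
$$

The square of the last term is at most $C\|G\|_{L^1}\le Ch^{1/2}$, which proves (9).

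On $\Gamma(t)$, continuity and incompressibility give $\nabla u^+-\nabla u^-=a\otimes\nu$ with $a\cdot\nu=0$. If $\mu_+=\mu_-$, the tangential part of (2) forces $a=0$. Then $|\nabla u^+-\nabla u^-|\le C|d|$, and the square of the last term is at most $C\|G\|_{L^2}^2\le Ch$. ∎

## 6 Conclusion and Discussion

We have proved convergence of a fully discrete front-tracking method for three-dimensional two-phase Navier-Stokes flow, on every time interval on which the exact flow is smooth. The proof rests on separating the principal part of the interfacial force from a remainder that dissipation can control, which resembles the splitting of the velocity in [LT]. Here the separation is made in the energy balance, so no pointwise information on the computed surface is needed. Irregular pieces of the front enter only through their total area.

Front tracking has many variants, and Theorem 1 concerns the one in Section 1.2. The argument uses that the force is the gradient of the discrete area, that spreading and interpolation use the same kernel, and that the inertial terms are energy-stable. We do not claim that the rates are optimal. We have not estimated the pressure error or the number of triangles, and the theorem does not extend past a change of topology of the exact interface.

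## A Appendix

### A.1 Proof of Lemma 1

Use normal coordinates $(y,r)$ in a collar of $\Gamma(t)$, with $r$ the signed distance. Extend the tangential components of $u|_{\Omega(t)}$ smoothly to $r>0$. Determine the normal component by integrating the divergence-free condition in $r$. This gives a smooth divergence-free extension $\tilde u$ to the collar.

For $r\ge0$, let $\varsigma$ be the flux two-form of $u-\tilde u$. It is closed and vanishes at $r=0$. By the Poincaré homotopy formula, it is the exterior derivative of the one-form $\int_0^r\iota_{\partial_r}\varsigma\,dr'$. This one-form is smooth and vanishes to second order at $r=0$. Hence $u-\tilde u=\operatorname{curl}(r^2b_1)$ for $r\ge0$, with $b_1$ smooth.

Extend $b_1$ smoothly to $r<0$, and multiply it by a cut-off equal to $1$ near $\Gamma(t)$. Call the result $b_0$. Then $U=u-\operatorname{curl}(r_+^2b_0)$ is divergence-free and equals $\tilde u$ near $\Gamma(t)$, so it is smooth. All these operations are smooth in $t$. ∎

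### A.2 Proof of Lemma 3

The pointwise bounds in part 1 hold because $I$ and $R$ are local, have $C^{1,1}$ kernels, and reproduce constants.

The function $k(s)=\sum_{l\ge0}\varphi'(s-\frac12-l)$ has compact support, because $\sum_l\varphi'(s-l)=0$. It satisfies

$$
\varphi'(s)=k(s+\tfrac12)-k(s-\tfrac12),\qquad\int k=1.
$$

Summation by parts gives $\partial_jIg(x)=\sum_yD_jg(y)\,k_j((x-y)/h)$. Here $k_j$ is the product of $k$ in the $j$-th variable and $\varphi$ in the others. This proves the identity in part 1. Averaging in one direction gives the identity for $R$.

For part 2, note that $\operatorname{div}Rv=I(\sum_iD_iv_i)$. The statement about $P$ is the divergence theorem on a cell.

The first assertions of part 3 are immediate from the definition of $P$. The operator $IP$ is local and reproduces affine fields. Subtracting from $z$ an affine field with gradient $\nabla z(x)$, we get

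$$
|\nabla IPz(x)-\nabla z(x)|\le Ch^{-3}\int_{B(x,ch)}|\nabla z(x')-\nabla z(x)|\,dx'.
$$

This proves the remaining assertion.

The first bound in part 4 holds because the triangles have diameter at most $2\theta h$. The second is the circumradius estimate (cf. [KT]), which we recall. Let $\mathsf d$, $\mathsf r$ and $\mathsf a$ be the diameter, circumradius and largest angle of a triangle, so that $\mathsf d=2\mathsf r\sin\mathsf a$. Let $L$ be the Lipschitz constant of $\nabla Iv$ on the triangle.

For each component of $Jv-Iv$, the derivative along an edge vanishes somewhere on that edge. It is therefore at most $L\mathsf d$ on the whole triangle. Using the two edges that enclose the angle $\mathsf a$, we find

$$
|\nabla_\Gamma(Jv-Iv)|\le\frac{CL\mathsf d}{\sin\mathsf a}\le CL\mathsf r\le C\theta|\nabla_hv|_*.
$$

Part 5 follows by subtracting the first-order Taylor polynomial of $U$ at $x$, which both $IP$ and $JP$ reproduce. ∎

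### A.3 Proof of Lemma 4

The convex set contains $0$, which gives the $L^2$-bound. It is invariant under lattice translations and under addition of constants. Thus $\mathcal P$ commutes with both operations and preserves integrals. The set is also closed under maxima and minima.

Suppose $g\le g'$, and let $e=(\mathcal Pg-\mathcal Pg')_+$. Use $\mathcal Pg-e$ and $\mathcal Pg'+e$ as competitors in the two projections. This gives

$$
(g-\mathcal Pg,e)\ge0\ge(g'-\mathcal Pg',e).
$$

Hence $\|e\|_{L^2}^2\le(g-g',e)\le0$, so $\mathcal P$ preserves order.

We now use the argument of Crandall and Tartar [CT]. For arbitrary $g,g'$,

$$
\int(\mathcal Pg-\mathcal Pg')_+\le\int\big(\mathcal P\max\{g,g'\}-\mathcal Pg'\big)=\int(g-g')_+.
$$

Apply this with $g'+s$ in place of $g'$, and again with the two functions exchanged. For all $s\ge0$,

$$
\int(|\mathcal Pg-\mathcal Pg'|-s)_+\le\int(|g-g'|-s)_+.
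$$

The case $s=0$ is the $L^1$-contraction. Next take $g'=g(\cdot+he_i)$ and integrate over $0<s<\alpha h$. Since $|D_i\mathcal Pg|\le\alpha$,

$$
\frac12\int|D_i\mathcal Pg|^2\le\int\min\big\{\tfrac12|D_ig|^2,\ \alpha|D_ig|\big\}.
$$

Finally, if none of the constraints at a lattice point is active, the value there can be varied freely, so $\mathcal Pg=g$ at that point. The remaining points occupy measure at most $2\alpha^{-2}\|\nabla_h\mathcal Pg\|_{L^2}^2$. ∎

## References

[BGV] G. Bai, H. Garcke and S. Veerapaneni, A convergent finite element method for two-phase Stokes flow driven by surface tension, preprint, 2025.

[BGN] J. W. Barrett, H. Garcke and R. Nürnberg, A stable parametric finite element discretization of two-phase Navier-Stokes flow, *J. Sci. Comput.* 63 (2015).

[CT] M. G. Crandall and L. Tartar, Some relations between nonexpansive and order preserving mappings, *Proc. Amer. Math. Soc.* 78 (1980).

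[EFG] L. C. Evans, M. Feldman and R. F. Gariepy, Fast/slow diffusion and collapsing sandpiles, *J. Differential Equations* 137 (1997).

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[FLO] M. A. Fernández, B. Li and M. A. Olshanskii, Convergence of a CutFEM for fluid-structure interaction with a deforming interface, arXiv:2608.08140.

[FH] J. Fischer and S. Hensel, Weak-strong uniqueness for the Navier-Stokes equation for two fluids with surface tension, *Arch. Ration. Mech. Anal.* 236 (2020).

[GG] C. Gruninger and B. E. Griffith, Composite B-spline regularized delta functions for the immersed boundary method: divergence-free interpolation and gradient-preserving force spreading, preprint, 2024.

[JS] R. L. Jerrard and D. Smets, On the motion of a curve by its binormal curvature, *J. Eur. Math. Soc.* 17 (2015).

[KT] K. Kobayashi and T. Tsuchiya, A Babuška-Aziz type proof of the circumradius condition, *Jpn. J. Ind. Appl. Math.* 31 (2014).

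[LMQ] B. Li, S. Ma and W. Qiu, Optimal convergence of the arbitrary Lagrangian-Eulerian interface tracking method for two-phase Navier-Stokes flow without surface tension, preprint, 2025.

[LSW] Y. Liang, P. Sun, C. Wang, Y. Chen and J. Han, Optimal convergence analysis of arbitrary Lagrangian-Eulerian finite element methods for two-phase Stokes flow problems with moving interface, arXiv:2609.32066.

[Li] G. M. Lieberman, Regularized distance and its applications, *Pacific J. Math.* 117 (1985).

[LT] F.-H. Lin and J. Tong, Solvability of the Stokes immersed boundary problem in two dimensions, *Comm. Pure Appl. Math.* 72 (2019).

[MP] A. X. Milewski and C. S. Peskin, Convergence of the immersed boundary method for an elastically bound particle immersed in a 2D Navier-Stokes fluid, arXiv:2510.06586.

[Mo] Y. Mori, Convergence proof of the velocity field for a Stokes flow immersed boundary method, *Comm. Pure Appl. Math.* 61 (2008).

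[Pe] C. S. Peskin, The immersed boundary method, *Acta Numer.* 11 (2002).

[PS] J. Prüss and G. Simonett, *Moving Interfaces and Quasilinear Parabolic Evolution Equations*, Birkhäuser, 2016.

[To] J. Tong, Regularized Stokes immersed boundary problems in two dimensions: well-posedness, singular limit, and error estimates, *Comm. Pure Appl. Math.* 74 (2021).

[Tr] G. Tryggvason et al., A front-tracking method for the computations of multiphase flow, *J. Comput. Phys.* 169 (2001).

[UT] S. O. Unverdi and G. Tryggvason, A front-tracking method for viscous, incompressible, multi-fluid flows, *J. Comput. Phys.* 100 (1992).
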